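\documentclass[11pt,onecolumn]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\def\myparagraph#1{\vspace{2pt}\noindent{\bf #1~~}}
\def\calQ{{\cal Q}}
\def\calA{{\cal A}}
\def\calK{{\cal K}}
\def\E{{\mathbb E}}
\def\R{{\mathbb R}}
\def\one{{\bf 1}}
\def\osc{\operatorname{osc}}
\def\vol{\operatorname{vol}}
\def\val{\operatorname{val}}
\def\Push{\mbox{\tt Push}}
\def\Charge{\mbox{\tt Charge}}
\def\Insert{\mbox{\tt Insert}}
\def\Search{\mbox{\tt Search}}

\begin{document}

\title{\Large\bf Minimizing a submodular function in almost quadratic time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study exact minimization of a real-valued submodular function on $n$ elements, given by an evaluation oracle.
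The fastest known algorithms make $\tilde O(n^2)$ oracle calls and spend $\tilde O(n^3)$ further time on a dense cutting plane method.

We give a randomized strongly polynomial algorithm that uses $n^{2+o(1)}$ oracle calls, $n^{2+o(1)}$ arithmetic operations and $n^{1+o(1)}$ memory.
It replaces the polytope of the cutting plane method with a sparse flow network, whose edges are sampled from the subgradients of the function.

In particular, a sum of bounded-arity and cardinality-dependent submodular terms of total size $M$ can be minimized in time $n^{1+o(1)}(n+M)$, whatever the values of the terms.
\end{abstract}

\section{Introduction}
Let $V$ be a set of $n$ elements and let $f:2^V\rightarrow\R$ be a submodular function. This paper is about the running time needed to compute
\begin{equation}
S^\ast\in\arg\min\,\{f(S)\:|\:S\subseteq V\}
\label{eq:problem}
\end{equation}
We write $EO$ for the time of one evaluation of $f$.
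For integer values bounded by $U$, Lee, Sidford and Wong~\cite{LSW} solve~\eqref{eq:problem} in time $O(n^2\log(nU)\cdot EO+n^3\log^{O(1)}(nU))$.
The best strongly polynomial bound was $\tilde O(n^3EO+n^4)$~\cite{LSW,DVZ,JLSZ} until Ene and Nguyen~\cite{EN} recently improved it to $O(n^2\log n\cdot EO+n^3\log^{O(1)}n)$.

Both of the fastest algorithms compute $\tilde O(n)$ subgradients and keep them in a dense matrix, so that each iteration takes at least $n^2$ operations.
For many functions, however, a whole subgradient can be computed in nearly linear time. The linear algebra then costs about $n$ times more than the function itself.
Our main result removes this overhead.

\begin{theorem}
There is a randomized algorithm that, given an evaluation oracle for a submodular function $f:2^V\rightarrow\R$, finds an exact minimizer of $f$ with high probability in time
$$n^{2+o(1)}\cdot EO+n^{2+o(1)}$$
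It stores $n^{1+o(1)}$ numbers. These bounds do not depend on the values of $f$.
\label{th:main}
\end{theorem}

Arithmetic operations and comparisons have unit cost. Every queried set is a prefix of the order given by an array $x\in\R^V$ kept in memory, and the cost of reading the set is part of $EO$.
We do not reduce the number of evaluations, which is larger than in~\cite{EN} by a factor $n^{o(1)}$.

The algorithm maintains a network with $\tilde O(n)$ edges. Its invariant is that the residual capacity of the cut $S^\ast$ stays small {\em in expectation}, so that an edge of very large capacity can safely be contracted.
Subgradients are routed through the network as flows, and saturated edges are thrown away.
The main difficulty is to create new edges, since a general submodular function is far from any cut function.
We obtain them by multiplying a subgradient inequality by a random affine function that is almost surely non-negative at the unknown minimizer, and correlating this function with the point where the subgradient is taken.

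\myparagraph{Applications}
Functions with cheap subgradients typically have the form
\begin{equation}
f(S)=\sum_{Q\in\calQ}f_Q(S\cap Q)
\label{eq:sum}
\end{equation}
with submodular terms $f_Q$. Kolmogorov~\cite{Kolmogorov} studied such sums, motivated by computer vision, and gave a capacity scaling algorithm whose complexity shows the contribution of each term.
Our algorithm minimizes~\eqref{eq:sum} in time
\begin{equation}
n^{1+o(1)}\Big(n+\sum\nolimits_Q|Q|\,\tau_Q\Big)
\label{eq:sumbound}
\end{equation}
where $\tau_Q$ depends on the term as follows (we assume that $g$ takes $O(1)$ time to evaluate):
\begin{itemize}
\item[(a)] $\tau_Q=1$ if $|Q|=O(1)$.
\item[(b)] $\tau_Q=1$ if $f_Q(S)=g(|S|)$, or $f_Q(S)=g(|S\cap Q'|,|S\cap Q''|)$ for disjoint $Q',Q''\subseteq Q$.
\item[(c)] $\tau_Q=|Q|+EO_Q$ in general, where $EO_Q$ is the time to evaluate $f_Q$.
\end{itemize}
The bound in~\cite{Kolmogorov} is at least quadratic in $n+\sum_Q|Q|$, has a factor $\log U$, and needs an exchange capacity oracle for general terms.

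\myparagraph{Related work}
Jiang~\cite{Jiang} showed that $O(n^2\log n)$ evaluations suffice if exponential time is allowed, and $\Omega(n\log n)$ evaluations are necessary for deterministic algorithms~\cite{CGJS}.
For sums~\eqref{eq:sum} with integer values, Dong et al.~\cite{DJLPY} need only $\tilde O(\sum_Q|Q|)$ subgradients of individual terms. If moreover the terms have bounded size, the reduction to maximum flow of Axiotis et al.~\cite{AKMSV} together with~\cite{Chen} gives almost linear weakly polynomial time, which is better than~\eqref{eq:sumbound} for moderate $U$.

We borrow several ideas. The outer loop is a perceptron method in a changing geometry, as in~\cite{DV} and in the rescaling algorithms of Dadush, V\'egh and Zambelli~\cite{DVZ}.
Blikstad et al.~\cite{Blikstad} ran a cutting plane method on single edges for bipartite matching, where the edges are part of the input.
Multiplying inequalities in $0/1$ variables is the lift-and-project operation~\cite{LS}.
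Our measure of progress uses the parallel-greedy graphs of Haeupler, Hershkowitz and Tan~\cite{HHT}, and the matching step below is modeled on their connection with length-constrained expanders~\cite{HHT,BHHT}.
Appendix A uses Lipschitz partitions of unity in the manner of Lee and Naor~\cite{LN}, and Appendix C adapts the two-pass greedy method of Gupta et al.~\cite{GRST}.

\section{Problem formulation}\label{sec:formulation}
We assume that $f(\varnothing)=0$ and that $n$ is sufficiently large. Let $N=V\cup\{s,t\}$ be the set of {\em nodes}.
For the analysis we fix a minimizer $S^\ast$, and denote by $u\in\{0,1\}^N$ the indicator vector of $S^\ast\cup\{s\}$.
A vector $w\in\R^N$ with zero sum is {\em valid} if $w\cdot u\le 0$.

The algorithm will merge nodes, and $N$ always stands for the current set of merged nodes. Set functions are restricted to unions of them.
A merge is {\em wrong} if $u$ takes different values on the two nodes. The analysis is stopped at the first wrong merge, so $u$ remains a vector on $N$.

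\myparagraph{Lov\'asz extension and greedy vectors}
For a number $\beta$ define
$$F(X)=f(X\cap V)-\beta\,[s\in X]+(\beta-f(V))\,[t\in X]\qquad\quad\forall X\subseteq N$$
This function is submodular, and $F(\varnothing)=F(N)=0$. We also write $F$ for its Lov\'asz extension, i.e.\ $F(x)$ is the maximum of $w\cdot x$ over the base polyhedron of $F$.
The {\em greedy vector} $w(x)$ has components $w_i(x)=F(P_i\cup\{i\})-F(P_i)$, where $P_i$ is the set of nodes that precede $i$ when $x$ is sorted in non-increasing order. Ties are broken by a fixed order. The following facts are standard~\cite{Fujishige}.
\begin{itemize}
\item[F1] $F$ is convex, is invariant under adding a constant to all components, and satisfies $F(x\vee y)+F(x\wedge y)\le F(x)+F(y)$.
\item[F2] The subgradients of $F$ at $x$ are the bases for which all level sets $\{i\:|\:x_i\ge\theta\}$ are tight. One of them is $w(x)$.
\item[F3] If $x\ge x'$ and $x_j=x'_j$ then $w_j(x)\le w_j(x')$.
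\end{itemize}
Call $x$ {\em interior} if $x_s$ is its unique largest component and $x_t$ is its unique smallest one. Let $\bar f(x)$ be the average of $f(\{i\in V\:|\:x_i\ge\theta\})$ over $\theta\in(x_t,x_s)$. For an interior $x$,
\begin{equation}
F(x)=(x_s-x_t)(\bar f(x)-\beta)\;\ge\;(x_s-x_t)F(u)
\label{eq:interior}
\end{equation}

\myparagraph{Tools}
Laplacian systems with polynomially bounded weights can be solved to accuracy $n^{-O(1)}$ in nearly linear time~\cite{ST}.
A minimum cost flow problem with $M$ arcs and polynomially bounded integer data can be solved, together with its dual, in time $M^{1+o(1)}$~\cite{Chen,Brand}.
We treat both as exact until section~\ref{sec:implementation}.

For a non-negative submodular function, a uniformly random subset has expected value at least $1/4$ of the maximum~\cite{FMV}. Hence the best of $O(\log n)$ random subsets attains $1/8$ of the maximum with high probability.

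A graph is {\em $h$-parallel-greedy} if its edges can be split into matchings $M_1,M_2,\ldots$ so that the ends of an edge of $M_k$ are never joined by a path with at most $h$ edges in $M_1\cup\ldots\cup M_{k-1}$.
Subgraphs inherit this property. Such a graph on $n$ nodes has $O(hn^{1+2/h})$ edges~\cite[Theorem 1.3]{BHHT}. We fix a power of two $h=\Theta(\log n)$, which makes this bound $O(n\log n)$.

\myparagraph{Notation}
We write $a\lesssim b$ if $a\le Kb$, where $K=n^{o(1)}$ is an explicit function of $n$ alone.
The algorithm has a small parameter $r=n^{-o(1)}$ that will be fixed last. Factors hidden in $\lesssim$ never depend on $r$ or on step sizes.
A computation is {\em fast} if it uses $n^{1+o(1)}$ operations and evaluations, and ``w.h.p.'' means with probability at least $1-n^{-3}$. The $i$-th unit vector is $\one_i$.

Section~\ref{sec:network} describes the network and reduces Theorem~\ref{th:main} to the task of finding one ``good step''.
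Section~\ref{sec:algorithm} states the algorithm and analyzes its three simpler steps. Section~\ref{sec:sampling} is devoted to the remaining step, which is the heart of the method.
Section~\ref{sec:implementation} deals with running time and precision.

\section{Reduction to a sparse flow network}\label{sec:network}
We maintain a multigraph $G$ on $N$. An edge $e=(i,j)$ has a {\em length} $\ell_e$, which is a power of two, and capacity $1/\ell_e$. It carries a flow $\varphi_e\in\R$ and a {\em charge} $b_e\ge0$, both zero when $e$ is created.
We denote $\partial_ex=x_i-x_j$. Initially $G$ is a star of unit-length edges centered at $s$.

Let $d$ be the shortest path metric of $G$ and $B(i,\sigma)=\{j\:|\:d(i,j)\le\sigma\}$. Lipschitz constants always refer to $d$.
The Laplacian $L$, the norm $\|\cdot\|_L$ on zero-sum vectors and the {\em center} $m$ are defined by
$$x^TLx=\sum_e(\partial_ex/\ell_e)^2\qquad\quad\|w\|_L^2=w^TL^+w\qquad\quad m=-L^+\sum_{e=(i,j)}\varphi_e(\one_i-\one_j)$$
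The network is modified by three operations:
\begin{itemize}
\item $\Push(w)$ adds $\partial_e(L^+w)/\ell_e^2$ to each $\varphi_e$.
\item $\Charge(b')$, for $b'\ge0$, adds $b'_e$ to each $b_e$. Its {\em cost} is $\sum_e\ell_eb'_e$.
\item $\Insert(i,j,\ell)$ creates an edge $(i,j)$ of length $\ell$.
\end{itemize}
The {\em load} of $e$ is $\lambda_e=(\ell_e\varphi_e)^2+\ell_eb_e$. The analysis tracks two quantities, neither of which is computed:
\begin{eqnarray*}
D&=&\sum\nolimits_e\big[\varphi_e\,\partial_eu+(1/\ell_e-b_e)\,|\partial_eu|\big]\\
\Psi&=&\sum\nolimits_\ell P_\ell\;-\;I/4\;-\;16\sum\nolimits_e\lambda_e
\end{eqnarray*}
Thus $D$ is the residual capacity of the cut $u$. In the second line $I$ is the number of calls to $\Insert$ so far, and $P_\ell$ is the largest size of an $h$-parallel-greedy set of inserted edges of length $\ell$ that are still in $G$.
For this definition an edge is attached, once and for all, to one original member of each of its end nodes. Merging nodes therefore does not affect $\Psi$. Star edges do not count in $I$ or $P_\ell$.

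\begin{proposition}
(a) $\Push(w)$ adds $w\cdot u$ to $D$ and $32\,w\cdot m-16\|w\|_L^2$ to $\Psi$. It changes each $\ell_e\varphi_e$ by at most $\|w\|_L$.

\noindent(b) $\Charge(b')$ subtracts $\sum_eb'_e|\partial_eu|$ from $D$, and $16$ times its cost from $\Psi$.

\noindent(c) $\Insert(i,j,\ell)$ adds $|u_i-u_j|/\ell$ to $D$. If $d(i,j)>h\ell$, it adds $3/4$ to $\Psi$.

\noindent(d) Let $y\in\R^N$ and $\theta>0$, and let $M$ be a matching whose pairs satisfy $|y_i-y_j|>h\theta$. Suppose that at most $|M|/2$ edges of length $\ell$ have $|\partial_ey|>\theta$. Then inserting all pairs of $M$ with length $\ell$ adds at least $|M|/4$ to $\Psi$.
\label{prop:operations}
\end{proposition}
\begin{proof}
The flow $\varphi'$ added by $\Push(w)$ satisfies $\sum_e\varphi'_e\partial_eu=w\cdot u$, $\sum_e\ell_e^2\varphi_e\varphi'_e=-w\cdot m$ and $\sum_e(\ell_e\varphi'_e)^2=\|w\|_L^2$. This gives (a), and (b) is immediate.
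In (c) the new edge can be appended, as a last matching, to a set attaining $P_\ell$.
In (d) we first remove the edges with $|\partial_ey|>\theta$ from such a set. No path with at most $h$ remaining edges joins a pair of $M$, so $M$ can be appended, and $P_\ell$ grows by at least $|M|/2$.
\end{proof}

\begin{definition}
A {\em step} is a random update consisting of at most one $\Push(w)$ with $\|w\|_L\le1/8$, at most one $\Charge$ of cost at most $1/8$, and then insertions of edges with lengths in $[n^{-5},n]$.
It is {\em good} if, given the current state, the resulting changes satisfy
$$\E[\Delta D]\le1\qquad\qquad\E[\Delta\Psi]\ge\epsilon_0$$
where $\epsilon_0=n^{-o(1)}$ is a fixed function of $n$.
\end{definition}

Every step is followed by a {\em clean-up}. We delete all edges with $\lambda_e\ge1/16$, replace deleted star edges by fresh copies, and merge the ends of every edge of length at most $n^{-4}$ (which stays in $G$ as a loop).
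A deletion lowers $\sum_\ell P_\ell$ by at most one, so the clean-up never decreases $\Psi$. Afterwards $n^{-4}<d(i,j)\le2$ for all distinct nodes $i,j$.
At all times $\ell_e(|\varphi_e|+b_e)\le\frac14+\frac18+\frac1{16}+\frac18<1$, so every term of $D$ is non-negative.

There are $O(\log n)$ possible lengths, hence $\sum_\ell P_\ell\le\bar\Psi$ for some $\bar\Psi=O(n\log^2n)$.
We {\em abort} the run after $T=\lceil10\bar\Psi/\epsilon_0\rceil=n^{1+o(1)}$ steps, or when $I>40\bar\Psi$, or when $s$ and $t$ are merged. In particular, $G$ always has $\tilde O(n)$ edges.

\begin{proposition}
Suppose that in every iteration before the first wrong merge we w.h.p.\ either output a minimizer of $f$ or prepare a good step, which is then executed with fresh randomness. Then a minimizer is output with probability at least $1/2$.
\label{prop:reduction}
\end{proposition}
\begin{proof}
Stop the process when it terminates, aborts, fails to prepare a good step, or is about to make a wrong merge. Let $T'\le T$ be the number of executed steps.
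Initially $\Psi=0$, so by optional stopping the final values satisfy
$$\epsilon_0\,\E[T']\;\le\;\E[\Psi]\;\le\;\bar\Psi-\E[I]/4$$
By Markov's inequality each of the events $T'=T$ and $I>40\bar\Psi$ has probability at most $1/10$.
Initially $D\le n+1$, and a clean-up adds at most $n+1$ to $D$. The final value of $D$ thus has expectation $O(nT)$.
A wrong merge requires a new edge that contributes at least $n^4$ to $D$, which has probability $O(nT/n^4)=o(1)$.
The probability of a failed preparation is $O(Tn^{-3})=o(1)$.
\end{proof}

To prove Theorem~\ref{th:main} it now suffices to give a fast implementation of such an iteration, and to return the best result of $O(\log n)$ runs.

\section{The algorithm}\label{sec:algorithm}
One iteration is shown in Figure~\ref{fig:iteration}. It uses a second norm, which measures how much a vector varies on balls of all sizes.

\begin{figure}[!t]
\centering
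\framebox[156mm][l]{
\begin{minipage}[l]{148mm}
\vspace{4pt}
\begin{itemize}
\item[S0] Compute the center $m$ and the partitions that define $\|\cdot\|$.
\item[S1] If~\eqref{eq:margin} fails, perform an {\em order step} and go to S6.
\item[S2] If the test for~\eqref{eq:poincare} fails, perform a {\em matching step} and go to S6.
\item[S3] Set $\beta=\bar f(m)$. If $w(m)=0$, output the elements merged with $s$ and terminate.
\item[S4] Take $y$ with $\|y\|=r$ and $w(m)\cdot y=-r\|w(m)\|_\ast$. \\
If $\|w(m+y)-w(m)\|_\ast\le\frac12\|w(m)\|_\ast$, perform a {\em descent step} and go to S6.
\item[S5] Perform a {\em sampling step}.
\item[S6] Clean up the network.
\end{itemize}
\vspace{0pt}
\end{minipage}}
\caption{\it {\bf One iteration.} The four kinds of steps are defined in sections~\ref{sec:order}--\ref{sec:descent} and~\ref{sec:sampling}.}
\label{fig:iteration}
\end{figure}

\myparagraph{The cluster norm}
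For suitable $\kappa,q=\Theta(\log n)$ consider the scales $\sigma_k=\kappa^{k-1}n^{-4}$, $k=0,1,\ldots$, up to the first one that is at least $2$.
For each $k$ we construct $q$ partitions of $N$ into {\em clusters} of diameter at most $\kappa\sigma_k/2$, such that every ball $B(i,\sigma_k)$ lies inside a cluster of one of them.
This is fast and succeeds w.h.p., because clustering with exponential shifts~\cite{MPVX} produces clusters of diameter $O(\sigma\log n)$ and leaves a given ball of radius $\sigma$ uncut with probability at least $1/2$.
At the lowest scale all clusters are singletons, and at the highest we take the partition $\{N\}$.

Let $\sigma_C$ be the scale of cluster $C$ and $\bar y_C$ the mean of $y$ over $C$. Summing over the clusters of all partitions, define
$$\|y\|^2=\sum_C\sigma_C^{-2}\sum_{i\in C}(y_i-\bar y_C)^2\qquad\qquad\|w\|_\ast=\max\,\{w\cdot y\:|\:\|y\|\le1\}$$
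Denote $\osc(y)=\max_iy_i-\min_iy_i$. The next proposition is proved in Appendix A.

\begin{proposition}
(a) $\osc(y)\lesssim\|y\|\le n^5\osc(y)$, and $\|\one_i-\one_j\|_\ast\lesssim d(i,j)$.

\noindent(b) If $y$ is $1$-Lipschitz and vanishes outside $X$, then $\|y\|^2\lesssim|X|$.

\noindent(c) If vectors $y_a$ have disjoint supports, then $\|\sum_ay_a\|^2\le2\sum_a\|y_a\|^2$.

\noindent(d) There is a fast construction of $O(\log^3n)$ {\em families} of vectors, called {\em atoms}. A family has one atom $\chi_C$ for each cluster $C$ of some partition. This atom is $O(\log n)$-Lipschitz, satisfies $0\le\chi_C\le\sigma_C$, and is non-zero at $i$ only if $B(i,\sigma_C/2)\subseteq C$.

\noindent(e) For a set $O$ of clusters of one family let $\chi_O=\sum_{C\in O}\chi_C$ and $\vol(O)=\sum_{C\in O}|C|$. Let $\calA$ consist of all vectors $\pm2^{-j}\chi_O$ with integer $0\le j\le\lceil\log_2n\rceil$ and $\vol(O)\le4^j$. There is $A_0\lesssim1$ such that every $y$ with $\|y\|\le1$ lies, up to an additive constant, in the convex hull of $A_0\calA$.
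\label{prop:norm}
\end{proposition}

\subsection{Order step}\label{sec:order}
Line S1 checks that
\begin{equation}
m_i-m_j>\frac{d(i,j)}{256h}\qquad\mbox{for all distinct $i,j$ such that $i=s$ or $j=t$}
\label{eq:margin}
\end{equation}
Suppose that a pair $(i,j)$ violates this, and write $d=d(i,j)$. Let $\gamma=1/(128hd)$, and let $\ell$ be the largest power of two below $d/h$.
We call $\Push(\gamma(\one_j-\one_i))$, and with probability $\gamma\ell$ we call $\Insert(i,j,\ell)$.
Since $u_i\ge u_j$, we have $\E[\Delta D]=0$. Routing along a shortest path shows that $\|\one_j-\one_i\|_L\le d$, so
$$\E[\Delta\Psi]\;\ge\;\frac34\cdot\frac{\gamma d}{2h}-\frac{32\gamma d}{256h}-16\gamma^2d^2\;=\;\frac1{1024h^2}$$
The step is therefore good.

\subsection{Matching step}\label{sec:matching}
To route a vector cheaply when its dual cluster norm is small, we need the network to satisfy
\begin{equation}
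\|w\|_L\lesssim\|w\|_\ast\qquad\mbox{for all zero-sum $w$}
\label{eq:poincare}
\end{equation}
If this fails, then many pairs of nearby nodes are separated by few edges. We can then pay for a path between one random pair, and insert all the pairs with a correspondingly small probability. Details are given in Appendix B.

\begin{proposition}
There is a fast test that w.h.p.\ either establishes~\eqref{eq:poincare} or prepares a good step.
\label{prop:matching}
\end{proposition}

\subsection{Descent step}\label{sec:descent}
From now on~\eqref{eq:margin} and~\eqref{eq:poincare} hold. Then $m$ is interior, and the choice of $\beta$ in S3 gives $F(m)=0$.
By~\eqref{eq:interior} we get $F(u)\le0$, so {\em every subgradient of $F$ is valid}.
If $w(m)=0$ then $F\ge0$. In that case $f(S^\ast)\ge\beta=\bar f(m)$, so all proper level sets of $m$ are minimizers and the output in S3 is correct.

Suppose that the condition in S4 holds, and let $w=w(m)$. Convexity gives
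$$F(m+y)\le w(m+y)\cdot y\le-r\|w\|_\ast/2$$
By Proposition~\ref{prop:norm}(a), $|y_i-y_j|\lesssim r\,d(i,j)$. So if $r$ is small enough then~\eqref{eq:margin} implies that $m+y$ is interior and $y_s-y_t\le m_s-m_t$.
Now~\eqref{eq:interior} yields $F(u)\le-\tau$, where $\tau=r\|w\|_\ast/(4(m_s-m_t))$. Hence the vector
$$\tilde w=\big(w+\tau(\one_s-\one_t)\big)/\|w\|_\ast$$
is valid, and $\tilde w\cdot m=r/4$. Since $\|\one_s-\one_t\|_\ast\lesssim d(s,t)\lesssim m_s-m_t$, we have $\|\tilde w\|_L\le K$ for some $1\le K\lesssim1$.
The step $\Push(r\tilde w/(4K^2))$ does not increase $D$ and adds at least $r^2/K^2$ to $\Psi$, so it is good.

\section{Sampling step}\label{sec:sampling}
In line S5 we know that the subgradient changes substantially near $m$. We will turn this change into a new edge.
First we locate a segment along which the change is comparable to {\em all} nearby subgradients. This is what makes the algorithm independent of the values of $f$. A proof is given in Appendix C.

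\begin{proposition}
In line S5 there is a fast procedure that w.h.p.\ finds a point $x_0$, numbers $W>0$ and $\rho\in[n^{-10},r]$, and a vector $v=\alpha\chi_O$ with the following properties. Here $X$ is the union of the clusters in $O$, and $z$ is any vector with $\|z\|\le\rho$.
\begin{itemize}
\item[(a)] $\|x_0-m\|\lesssim r$, \ $|\alpha|\sqrt{|X|}\lesssim\rho$ \ and \ $\|w(m)\|_\ast\le W$.
\item[(b)] $\|w(x_0+\theta v+z)\|_\ast\le2W$ for all $\theta\in[-1,1]$.
\item[(c)] $\big(w(x_0+v+z)-w(x_0-v+z)\big)\cdot v\ge\rho W$.
\end{itemize}
\label{prop:segment}
\end{proposition}

In the rest of this section we divide $F$ by $W$, so that $W=1$.

\subsection{Cells and shapes}
Let $\Lambda_0=32h$, $\Lambda=3\Lambda_0+1$ and $\nu=2^{\sqrt{\log_2n}}$. Draw $\Theta(\nu\log n)$ random orders of $N$.
For each order and each power of two $\sigma\in[n^{-4.5},1]$ form a {\em batch} of cells as follows. A node $o$ is the center of a {\em cell} of radius $\sigma$ if it comes first in $B(o,4\sigma)$ and $B(o,2\sigma)\subseteq X$.

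Cell $a$ has center $o_a$, radius $\sigma_a$ and ball $B_a=B(o_a,2\sigma_a)$. The balls of one batch are disjoint, so $\sum_a|B_a|\lesssim|X|$.
By Proposition~\ref{prop:norm}(c), vectors $y_a$ supported in $B_a$ satisfy
\begin{equation}
\Big\|\sum\nolimits_ay_a\Big\|^2\lesssim\sum\nolimits_a\|y_a\|^2
\label{eq:orthogonal}
\end{equation}
If in addition they are $\Lambda$-Lipschitz, then Proposition~\ref{prop:norm}(b) and~\eqref{eq:orthogonal}, applied with suitable signs, give
\begin{equation}
\sum\nolimits_a\|y_a\|^2\lesssim|X|\qquad\qquad\sum\nolimits_a|w\cdot y_a|\lesssim\|w\|_\ast\sqrt{|X|}
\label{eq:total}
\end{equation}

A {\em shape} for cell $a$ is a $\Lambda$-Lipschitz vector $\psi_a$ that equals $\sigma_a$ at $o_a$, is non-positive outside $B(o_a,\sigma_a)$, and vanishes outside $B_a$. An example is $(\sigma_a-d(o_a,\cdot))^+$.
Let $\calK_a$ be the polytope of shapes and $\calK=\prod_a\calK_a$. However the shapes are chosen, they dominate $v$ in the following sense.

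\begin{proposition}
W.h.p., for all $\psi\in\calK$ and all $i,j\in N$,
$$(v_i-v_j)^2\lesssim\alpha^2\sum\nolimits_a\big(\psi_a^+(i)-\psi_a^+(j)\big)^2$$
\label{prop:cells}
\end{proposition}
\begin{proof}
We may assume that $i\ne j$ and $v_i\ne0$. Let $\sigma_O$ be the scale of the clusters in $O$, and $R=\frac12\min\{d(i,j),\sigma_O\}$.
By Proposition~\ref{prop:norm}(d), $|v_i-v_j|\lesssim|\alpha|R$ and $B(i,R)\subseteq X-\{j\}$.

Consider the radii $R_k=R/(20\Lambda)^k$. Balls have between $1$ and $n+2$ nodes, so $|B(i,R_k)|\le\nu|B(i,R_{k+1})|$ for some $k\le\sqrt{\log_2n}+1$.
Let $\sigma$ be the power of two in $(R_k/10,R_k/5]$. Since $\Lambda=O(\log n)$, we have $R\lesssim\sigma$.

In a random order, the first node $o$ of $B(i,5\sigma)$ lies in $B(i,\sigma/(2\Lambda))$ with probability at least $1/\nu$. So w.h.p.\ this happens in one of our orders, for all pairs $i,j$ simultaneously.
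As $B(o,4\sigma)\subseteq B(i,5\sigma)\subseteq X-\{j\}$, node $o$ is the center of a cell $a$ of radius $\sigma$. Each of its shapes has $\psi_a(i)\ge\sigma/2$ and $\psi_a(j)=0$.
\end{proof}

\subsection{Random perturbations}
Let $\xi_a$ be independent standard Gaussians conditioned on $|\xi_a|\le\sqrt{24\ln n}$. Let $\theta$ be uniform in $[-1,1]$, and let the components of $\zeta\in\R^N$ be independent, with a smooth density supported in $[-\rho n^{-6},\rho n^{-6}]$.
A {\em round} with shapes $\psi\in\calK$ draws these variables and computes
\begin{equation}
w=w(x)\qquad\mbox{at}\qquad x=x_0+\theta v+p\sum\nolimits_a\xi_a\psi_a^+\;+\;\zeta
\label{eq:round}
\end{equation}
By~\eqref{eq:orthogonal} and~\eqref{eq:total} we can fix $p\gtrsim\rho/\sqrt{|X|}$ such that always $\|x-x_0-\theta v\|\le\rho$. Then $\|w\|_\ast\le2$.

\begin{proposition}
For every $\psi\in\calK$ we have $\E\big[\sum_a\xi_a\,w\cdot\psi_a\big]\gtrsim\sqrt{|X|}$.
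\label{prop:curvature}
\end{proposition}
\begin{proof}
The function $\tilde F(y)=\E_\zeta F(y+\zeta)$ is smooth, has gradient $\E_\zeta w(y+\zeta)$, and satisfies F1.
Hence its Hessian has non-positive off-diagonal entries and zero row sums. The same is true for $H=\E[\nabla^2\tilde F(x-\zeta)]$, so
$$y^THy'=\sum\nolimits_{i<j}c_{ij}(y_i-y_j)(y'_i-y'_j)\qquad\mbox{with }c_{ij}\ge0$$
Integrating over $\theta$ and using Proposition~\ref{prop:segment}(c), we get $v^THv\ge\rho/2$.
Integration by parts over $\xi_a$ shows that $\E[\xi_aw]=pH\psi_a^+$, up to a boundary term of dual norm $O(n^{-12})$. By~\eqref{eq:total} these terms contribute $o(1/n)$ to our sum.
For the main terms, Proposition~\ref{prop:cells} gives
$$p\sum_a\psi_a^TH\psi_a^+\;\ge\;p\sum_{i<j}c_{ij}\sum_a\big(\psi_a^+(i)-\psi_a^+(j)\big)^2\;\gtrsim\;\frac{p\,v^THv}{\alpha^2}\;\gtrsim\;\frac{p\,|X|}{\rho}\;\gtrsim\;\sqrt{|X|}\qquad\qedhere$$
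\end{proof}

We need one collection of vectors that has a large product with all shapes at once. To get it, we play $J$ rounds, choosing the shapes by online learning. Let $\xi^k,w^k$ be the outcome of round $k$, and let the loss in this round be the linear function $\psi\mapsto\sum_a\xi_a^k\,w^k\cdot\psi_a$.

In the Euclidean norm $|\psi|^2=\sum_a\|\psi_a\|^2$ the set $\calK$ has diameter $\lesssim\sqrt{|X|}$ by~\eqref{eq:total}, and the losses have Lipschitz constant $\lesssim1$ by~\eqref{eq:orthogonal}.
Start from any $\psi^1\in\calK$. In each round take the minimizer over $\calK$ of the sum of the previous losses plus $\sqrt{J/|X|}\cdot|\psi-\psi^1|^2$.
This is the follow-the-regularized-leader rule, whose regret is $\lesssim\sqrt{J|X|}$ for every sequence of such losses~\cite[Chapter 5]{Hazan}. Define
$$\bar w=\frac1J\sum_kw^k\qquad\qquad R_a=\frac1J\sum_k\xi_a^kw^k$$
By Proposition~\ref{prop:curvature} the expected loss in each round is $\gtrsim\sqrt{|X|}$. For a large enough $J\lesssim1$ the regret per round is less than half of this, and so
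\begin{equation}
\E\Big[\sum\nolimits_a\,\min_{\psi_a\in\calK_a}R_a\cdot\psi_a\Big]\gtrsim\sqrt{|X|}
\label{eq:gain}
\end{equation}

\subsection{A valid quadratic inequality}
For a cell $a$ let $u^a_i=|u_i-u_{o_a}|$. Then $-R_a\cdot u^a$ is the capacity of the cut $u$ in a star with center $o_a$ and signed capacities $-R_a(i)$. The next statement says that these stars can be added to $\bar w$ for free.

\begin{proposition}
There is a number $c\le1/\sqrt{|X|}$ with $c\gtrsim1/\sqrt{|X|}$ such that
$$\E\Big[\bar w\cdot u-c\sum\nolimits_aR_a\cdot u^a\Big]\le1$$
\label{prop:valid}
\end{proposition}
\begin{proof}
Let $s_a=2u_{o_a}-1\in\{-1,1\}$. If $s_a=-1$ then $u^a=u$, and otherwise $u^a=1-u$. Since $w^k$ has zero sum, $-w^k\cdot u^a=s_a\,w^k\cdot u$ in both cases. Therefore
$$w^k\cdot u-c\sum\nolimits_a\xi^k_a\,w^k\cdot u^a\;=\;(w^k\cdot u)\Big(1+c\sum\nolimits_as_a\xi_a^k\Big)$$
The first factor is non-positive, because $w^k$ is valid. The signs $s_a$ do not depend on $\xi^k$, and there are $\lesssim|X|$ cells. By Hoeffding's inequality we can choose $c$ so that the second factor is negative with probability at most $n^{-10}$.
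The product never exceeds $n^7$, since $|w^k\cdot u|\le2\|u\|\le2n^5$. Averaging over $k$ gives the claim.
\end{proof}

\subsection{From signed stars to edges}
The stars are dense and have negative capacities. We will pay for the negative ones by charges along paths, and replace the positive ones by a single random edge. Shapes are essentially the dual variables of this conversion. The following statement is proved in Appendix D.

\begin{proposition}
There is $\gamma_0\gtrsim1$ such that for every $\gamma\le\gamma_0$ we can, after the $J$ rounds, perform a random $\Charge$ of cost at most $1/8$ and at most one $\Insert$ whose joint effect satisfies
\begin{eqnarray*}
\E[\Delta D]&\le&-\gamma c\;\E\Big[\sum\nolimits_aR_a\cdot u^a\Big]\\
\E[\Delta\Psi]&\ge&\frac{3\gamma c}{4h}\;\E\Big[\sum\nolimits_a\,\min_{\psi_a\in\calK_a}R_a\cdot\psi_a\Big]
\end{eqnarray*}
The computation is fast. Expectations include the randomness of the rounds.
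\label{prop:convert}
\end{proposition}

The sampling step consists of the $J$ rounds, the call $\Push(\gamma\bar w)$, and the operations of Proposition~\ref{prop:convert}.

\begin{proposition}
For suitable $r,\gamma=n^{-o(1)}$ the sampling step is good.
\end{proposition}
\begin{proof}
By Propositions~\ref{prop:operations}(a), \ref{prop:valid} and~\ref{prop:convert}, $\E[\Delta D]\le\gamma\le1$.
The point $x$ in~\eqref{eq:round} satisfies $\|x-m\|\lesssim r$, since $\|v\|\lesssim|\alpha|\sqrt{|X|}\lesssim r$. Using $F(m)=0$ we get
$$w(x)\cdot m\;=\;F(x)-w(x)\cdot(x-m)\;\ge\;(w(m)-w(x))\cdot(x-m)\;\ge\;-3\|x-m\|$$
Also $\|\bar w\|_L\lesssim1$ by~\eqref{eq:poincare}. Combining these bounds with~\eqref{eq:gain} and Proposition~\ref{prop:convert} gives
$$\E[\Delta\Psi]\;\ge\;\gamma/K-K\gamma r-K\gamma^2$$
for some $K\lesssim1$. We now fix $r,\gamma\le1/(4K^2)$, small enough to meet the earlier requirements on them and to ensure $\gamma\|\bar w\|_L\le1/8$. Then $\E[\Delta\Psi]\ge\gamma/(2K)$.
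\end{proof}

Taking for $\epsilon_0$ the smallest of the gains of the four kinds of steps, we have verified the hypothesis of Proposition~\ref{prop:reduction}.

\section{Efficient implementation}\label{sec:implementation}
It remains to check that an iteration is fast. Line S1 needs two shortest path computations.
The form $\|\cdot\|^2$ is the Schur complement of the sparse Laplacian that joins an extra node for each cluster $C$ to the members of $C$, with weights $\sigma_C^{-2}$. So $\|w\|_\ast$ and a vector attaining it are found by one Laplacian solve.
For a random order, the distance from every node to the nearest earlier node can be computed in nearly linear time w.h.p.~\cite{Cohen}. This gives the cells.

We store $\psi_a$ and $R_a$ only on $B_a$. The polytope $\calK_a$ is described by difference constraints on the edges meeting $B_a$, so linear optimization over $\calK$ is the dual of a minimum cost flow problem of size $n^{1+o(1)}$.
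We compute the shapes of each round by $J$ iterations of the Frank--Wolfe method. For a quadratic with leading term $\lambda|\psi|^2$ on a set of diameter $\delta$ this leaves an error $O(\lambda\delta^2/J)$, also with an approximate linear oracle~\cite{Jaggi}.
By strong convexity the result is within distance $O(\delta/\sqrt J)$ of the exact minimizer, so the regret remains $\lesssim\sqrt{J|X|}$.

\myparagraph{Precision}
All vectors passed to the network or to a flow solver are normalized, and so have entries bounded by $n^{O(1)}$. We solve Laplacian systems to relative accuracy $n^{-C}$ and round flows, charges and demands to accuracy $n^{-C}$, for a large constant $C$.
Tests on dual norms are then correct up to a factor $1+o(1)$, which affects only constants.
The continuous random variables are generated to the same accuracy. Because of the term $\zeta$, this changes the order of the components in~\eqref{eq:round} with probability $n^{O(1)-C}$.
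Altogether the expected changes of $D$ and $\Psi$ in a step move by $n^{O(1)-C}$, which is harmless for Proposition~\ref{prop:reduction}.
Only $O(\log n)$-bit numbers are carried from one iteration to the next, so for rational $f$ all numbers have polynomial size. This completes the proof of Theorem~\ref{th:main}.

\myparagraph{Sums of terms}
The algorithm accesses $f$ only through components of greedy vectors; note that $F(x)=w(x)\cdot x$. Within an iteration each entry $x_i$ is changed $n^{o(1)}$ times, and each component $w_i(x)$ is requested $n^{o(1)}$ times.
The component of a merged node is the sum of those of its members, placed consecutively.
For a function~\eqref{eq:sum} we keep the elements of every $Q$ (and of $Q'$, $Q''$) in a balanced search tree ordered by $x$. An update or a request for $i$ then takes $O(\sum_{Q\ni i}\tau_Q\log n)$ time, which yields~\eqref{eq:sumbound}.

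\section{Conclusions and future work}
We showed that a general submodular function can be minimized at an average cost of $n^{o(1)}$ operations per evaluation, with $n^{2+o(1)}$ evaluations in total. Everything that has to be remembered between iterations fits in a network with $\tilde O(n)$ edges.

The factors hidden in $n^{o(1)}$ are large, and we do not expect the method to be practical as it stands. They come from the flow solver and from Proposition~\ref{prop:cells}; it would be interesting to make them polylogarithmic.
Randomness is used in an essential way, since the new edges are justified only in expectation and only for one fixed minimizer.
Finally, each iteration recomputes its geometry from scratch, while a sampling step inserts at most one edge. A subquadratic running time would require cheaper iterations or more progress in each of them.

\section*{Appendix A: Proof of proposition~\ref{prop:norm}}
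\myparagraph{Proof of parts (b) and (c)}
Consider a cluster $C$. If $C\subseteq X$ then $|y_i-\bar y_C|\le\kappa\sigma_C$ on $C$. Otherwise $y$ vanishes somewhere in $C$, so $|y_i|\le\kappa\sigma_C$ on $C$, and we use $\sum_{i\in C}(y_i-\bar y_C)^2\le\sum_{i\in C}y_i^2$.
In both cases $C$ contributes at most $\kappa^2|C\cap X|$ to $\|y\|^2$. There are $O(\log^2n)$ partitions, which gives (b).
Part (c) holds because $\|y\|^2$ is a non-negative combination of terms $(y_i-y_j)^2$, and each of them involves at most two of the supports.

\myparagraph{Proof of part (d)}
For a cluster $C$ of scale $\sigma_k$ let
$$g_C(i)=\min\big\{1,\;(d(i,N-C)/\sigma_k-1/2)^+\big\}\qquad\qquad p_C=g_C\Big/\sum\nolimits_{C'}g_{C'}$$
where the sum is over all clusters of scale $\sigma_k$, and $g_N=1$. The denominator is at least $1/2$, because each ball of radius $\sigma_k$ lies in a cluster. It is $(q/\sigma_k)$-Lipschitz, because within one partition the sum is a maximum.
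Hence the functions $p_C$ of one scale sum to $1$ and are $O(q/\sigma_k)$-Lipschitz.

A family corresponds to a partition of scale $\sigma_k$ and a partition of scale $\sigma_{k+1}$. Let $C$ be a cluster of the first and $C'$ of the second. If $p_Cp_{C'}\ne0$ then $C\subseteq C'$, since $C$ has diameter at most $\sigma_{k+1}/2$.
So for each $C$ there is at most one such $C'$. We set $\chi_C=\sigma_kp_Cp_{C'}$, or $\chi_C=0$ if there is none. The stated properties are clear.

\myparagraph{Proof of part (e)}
Let $\|y\|\le1$, and let $y^k=\sum_Cp_C\,\bar y_C$, summing over the clusters of scale $\sigma_k$. Then $y^0=y$, the last $y^k$ is constant, and
$$y^k-y^{k+1}=\sum\nolimits_{C,C'}p_Cp_{C'}\,(\bar y_C-\bar y_{C'})$$
Thus, up to a constant, $y$ is the sum over all families of $\kappa\sum_C\alpha_C\chi_C$, where $\alpha_C=(\bar y_C-\bar y_{C'})/\sigma_{k+1}$ (and $\alpha_C=0$ if $\chi_C=0$). By Jensen's inequality each family satisfies
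$$\sum\nolimits_C\alpha_C^2|C|\;\le\;\sigma_{k+1}^{-2}\sum\nolimits_{C'}\sum\nolimits_{i\in C'}(y_i-\bar y_{C'})^2\;\le\;1$$
Expanding the numbers $|\alpha_C|\le1$ in binary, we obtain $\sum_C\alpha_C\chi_C=\sum_{j\ge0}2^{-j}(\chi_{O_j^+}-\chi_{O_j^-})$ with $\vol(O_j^\pm)\le4^j$.
For $j\le j_0=\lceil\log_2n\rceil$ the vectors $\pm2^{-j}\chi_{O_j^\pm}$ belong to $\calA$, and for $j>j_0$ they belong to $2^{j_0-j}\calA$. Since $0\in\calA$, the claim holds with $A_0=O(\log^5n)$.

\myparagraph{Proof of part (a)}
The lower bound on $\|y\|$ comes from the cluster $N$, and the upper bound from $\sigma_C\ge n^{-4}/\kappa$.
Vectors in $\calA$ are $O(\log n)$-Lipschitz, so (e) implies $|y_i-y_j|\lesssim d(i,j)\|y\|$.

\section*{Appendix B: Proof of proposition~\ref{prop:matching}}
By $O(\log n)$ iterations of the power method from a random start we find, w.h.p., a vector $y$ whose ratio $\|y\|^2/y^TLy$ is at least half of the maximum.
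Let $q'=O(\log^2n)$ be the number of partitions. If the ratio is at most $2q'(1000\kappa h)^2$, then $\|x\|^2\lesssim x^TLx$ for all $x$, and~\eqref{eq:poincare} follows by duality.

Otherwise some partition, of scale $\sigma$, contributes more than $2(1000\kappa h)^2\,y^TLy$ to $\|y\|^2$. Let $\ell$ be the power of two in $[500\kappa\sigma,1000\kappa\sigma)$.
In each cluster of this partition pair the node with the $k$-th smallest value of $y$ with the node with the $k$-th largest value. The two nodes of a pair lie on opposite sides of a median, so
$$\sum_{\mbox{\scriptsize pairs}}(y_i-y_j)^2\;\ge\;\sum_C\sum_{i\in C}(y_i-\bar y_C)^2\;>\;2h^2\ell^2\,y^TLy\;\ge\;2h^2\sum_{e:\ell_e=\ell}(\partial_ey)^2$$
Write each square as $z^2=\int_0^\infty2\theta\,[\,|z|>\theta]\,d\theta$. It follows that for some $\theta>0$ the set $M$ of pairs with $|y_i-y_j|>h\theta$ is more than twice as large as the set of edges of length $\ell$ with $|\partial_ey|>\theta$. We find such a $\theta$ by sorting.

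The step picks a uniformly random pair of $M$ and charges $1/\ell$ to every edge of a shortest path between its nodes. This costs at most $\kappa\sigma/(2\ell)\le1/1000$. Then, with probability $1/|M|$, it inserts all pairs of $M$ with length $\ell$.
In expectation the insertions add $\frac1{\ell|M|}\sum_{(i,j)\in M}|u_i-u_j|$ to $D$, and by the triangle inequality the charge removes at least as much.
By Proposition~\ref{prop:operations}(b,d), $\E[\Delta\Psi]\ge1/4-16/1000$. So the step is good.

\section*{Appendix C: Proof of proposition~\ref{prop:segment}}
A {\em jump of width $R$} consists of points $x,x'$ with $\|x-x'\|\le R/2$ and subgradients $w,w'$ of $F$ at these points such that
$$W_0:=\|w'-w\|_\ast\;\ge\;\tfrac12\max\{\|w\|_\ast,\|w(m)\|_\ast\}$$
The failed test in S4 provides a jump of width $2r$ with $x=m$. Given a jump, define
$$\Gamma(y)=F(x+y)-w\cdot(x+y)\qquad\qquad\Gamma^\ast=\max\,\{\Gamma(y)\:|\:\|y\|\le R\}$$
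The function $\Gamma$ is non-negative, vanishes at $0$, and has the properties in F1. Since $w'-w$ is a subgradient of $\Gamma$ at $x'-x$, we have $\Gamma^\ast\ge RW_0/2$.

Below we only inspect points $x+y$ with $\|y\|\le AR$, for a fixed integer $A$ with $\log_2n\le A\lesssim1$. Let $K=4A$. We say that there is an {\em overflow} at $y$ if $\|w(x+y)\|_\ast>4^{K+1}W_0$.
Put $Z=(4^{K+1}+2)W_0AR$. If there is no overflow at $y$, then $|(w(x+y)-w)\cdot y'|\le Z$ whenever $\|y'\|\le AR$; in particular $\Gamma(y)\le Z$.

We first show how to find either an overflow or the required segment, and then how to deal with overflows.

\myparagraph{Approximating $\Gamma^\ast$}
For $\mu\ge RW_0/2$ we describe a procedure $\Search(\mu)$. Unless it detects an overflow, it returns a vector $v=\alpha'\chi_{T}$ with $|\alpha'|\sqrt{\vol(T)}\le3A_0R$, and if $\mu\le\Gamma^\ast$ then w.h.p.\ $\Gamma(v)\ge\mu/50$.

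Suppose that $\mu\le\Gamma^\ast$. By convexity and Proposition~\ref{prop:norm}(e) there are a family, a number $\alpha=\pm A_0R\,2^{-j}$ and a set $O$ with $\vol(O)\le4^j$ and $\Gamma(\alpha\chi_O)\ge\mu$.
The procedure tries all families and all such $\alpha$, and returns the best candidate it sees. Fix one choice, and let $\tau=\mu/(16\cdot4^j)$.

A {\em scan} starts with $T=\varnothing$ and goes through the clusters $C$ with $|C|\le4^j$. For the current $y=2\alpha\chi_T$ consider the convex function $\omega(\theta)=\Gamma(y+\theta\alpha\chi_C)-\Gamma(y)$.
Its subgradient $\omega'(\theta)=(w(x+y+\theta\alpha\chi_C)-w)\cdot\alpha\chi_C$ needs only the components in $C$ of a greedy vector.
If $|\omega'(0)|$ or $|\omega'(1)|$ exceeds $Z$, we have found an overflow. Otherwise take $i_0=O(K)$ with $2^{-i_0}Z\le\tau$ and compute $S=\sum_{i=0}^{i_0}2^{-i-1}\omega'(2^{-i})$. Monotonicity of $\omega'$ gives
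$$\omega(1)\le S+\tau\qquad\qquad\omega(2)\ge2S-\tau$$
We add $C$ to $T$ if $S\ge\tau|C|$. Thus $\omega(2)\ge\tau|C|$ for an accepted cluster, and $\omega(1)\le2\tau|C|$ for a rejected one.
If $\vol(T)$ reaches $4^j$ we stop with the candidate $2\alpha\chi_T$, whose value is at least $\mu/16$.

Otherwise let $T_1$ be the final set, and run a second scan on the clusters outside $T_1$. Assume that it also runs to the end, with result $T_2$.
The candidates are then $y_k=2\alpha\chi_{T_k}$ and $\alpha\chi_{T'}$ for $O(\log n)$ random subsets $T'\subseteq T_k$, where $k=1,2$.

To analyze them, let $O'=O-(T_1\cup T_2)$. Atoms of a family are non-negative and have disjoint supports, so F1 implies diminishing returns. Both scans rejected all clusters of $O'$, hence
$\Gamma(y_k+\alpha\chi_{O'})\le\Gamma(y_k)+\mu/8$ for $k=1,2$. The meet or the join of these two arguments is $\alpha\chi_{O'}$. Using F1 and $\Gamma\ge0$, we get
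\begin{eqnarray*}
\mu\;\le\;\Gamma(\alpha\chi_O)&\le&\Gamma(\alpha\chi_{O'})+\Gamma(\alpha\chi_{O\cap T_1})+\Gamma(\alpha\chi_{O\cap T_2})\\
&\le&\mu/4+\Gamma(y_1)+\Gamma(y_2)+\Gamma(\alpha\chi_{O\cap T_1})+\Gamma(\alpha\chi_{O\cap T_2})
\end{eqnarray*}
One of the last four terms is at least $3\mu/16$. The function $T'\mapsto\Gamma(\alpha\chi_{T'})$ is non-negative and submodular, so random subsets of $T_k$ lose at most a factor $8$. This proves the claim.

All sets in a scan have volume $O(4^j)$. By Proposition~\ref{prop:norm}(b) all vectors above, and also $\pm2v$, have norm $\lesssim R$. This determines $A$, independently of $K$.

\myparagraph{Constructing the segment}
Run $\Search(\mu)$ for $\mu=2^iRW_0/2$, $i=0,1,\ldots$, and check each result $v$ for an overflow at $\pm2v$. Stop when $\Gamma(v)<\mu/50$.
Suppose that no overflow is detected. Then $\Gamma(v)\le\Gamma(2v)\le Z$ each time, so there are $O(K)$ calls. At the end $\mu>\Gamma^\ast$, so the result $v$ of the previous call has $\Gamma(v)\ge\Gamma^\ast/100$.

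The function $\bar\Gamma(\theta)=\Gamma(\theta v)+\Gamma(-\theta v)$ is non-decreasing for $\theta\ge0$, and $\bar\Gamma(2)\le2^{K'}\bar\Gamma(1)$ for an integer $K'=O(K)$.
Hence one of the points $\theta=1+i/K'$, $0\le i<K'$, satisfies $\bar\Gamma(\theta+1/K')\le2\bar\Gamma(\theta)$.
Replace $v$ by $\theta v$, and put $\bar\mu=\Gamma(v)+\Gamma(-v)\ge\Gamma^\ast/100$ and $\epsilon=1/(100K')$. For $|\theta'|\le1$ and $\|y\|\le\epsilon R$ convexity gives
$$\Gamma(\theta'v+y)\;\le\;(1-\epsilon)\,\Gamma\Big(\frac{\theta'v}{1-\epsilon}\Big)+\epsilon\,\Gamma(y/\epsilon)\;\le\;2\bar\mu+\epsilon\Gamma^\ast\;\le\;3\bar\mu$$
As $\Gamma\ge0$, all subgradients of $\Gamma$ at points $\theta'v+z$ with $\|z\|\le\epsilon R/2$ have dual norm at most $W:=6\bar\mu/(\epsilon R)$.
From $\bar\mu\ge RW_0/200$ we get $W\ge2W_0\ge\max\{\|w\|_\ast,\|w(m)\|_\ast\}$.

Let $x_0=x$ and $\rho=\epsilon R/30$, so that $\rho W=\bar\mu/5$. Property (b) and the last two bounds in (a) follow. By convexity the left side of (c) is at least
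$$\Gamma(v+z)+\Gamma(-v+z)-2\Gamma(z)\;\ge\;\bar\mu-4\rho W\;=\;\rho W$$

\myparagraph{Handling overflows}
Suppose that there is an overflow at $y$. Let $w_0=w$ and $w_i=w(x+iy/K)$ for $i=1,\ldots,K$. Take the first $i$ with $\|w_i\|_\ast>4^{i+1}W_0$.
Then $i\ge1$, $\|w_{i-1}\|_\ast\le4^iW_0$ and $\|w_i-w_{i-1}\|_\ast\ge3\cdot4^iW_0$. The two points are at distance at most $AR/K=R/4$, so they form a jump of width $R/2$.
We start again with this jump. In total the point $x$ moves by at most $4Ar$.

After $O(\log n)$ overflows we have $R\le n^{-9}$, and we proceed differently. By Proposition~\ref{prop:norm}(a) we may shift $x'$ by a constant so that $|x_i-x'_i|\le n^{-8}$ for all $i$.
Sort all the numbers $x_i,x'_i$, cut the sorted list at the gaps larger than $n^{-8}$, and replace each number by the smallest one in its block.
This monotone map sends $x$ and $x'$ to the same point $\tilde x$, and $\|\tilde x-x\|\le n^5\cdot2(n+2)n^{-8}\le r$.
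Level sets of $\tilde x$ are level sets of both $x$ and $x'$, so by F2 both $w$ and $w'$ are subgradients at $\tilde x$. We continue with $x=x'=\tilde x$ and $R=n^{-9}$.

Distinct components of $x$ now differ by more than $n^{-8}$, while $\osc(y)<n^{-8}$ whenever $\|y\|\le AR$. Hence every inspected vector $w(x+y)$ is a subgradient at $x$.
For $S\subseteq N$ with indicator vector $\one_S$ consider the non-negative submodular function $g(S)=n^9\,\Gamma(n^{-9}\one_S)$, and let $g^\ast$ be its maximum.
For the same reason, $g(S)$ is the maximum of $(\hat w-w)\cdot\one_S$ over the subgradients $\hat w$ at $x$, and it is attained by $w_S=w(x+n^{-9}\one_S)$.
By Proposition~\ref{prop:norm}(a), all these subgradients satisfy $\|\hat w-w\|_\ast\lesssim g^\ast$.

Random sampling finds a set $S$ with $g(S)\ge g^\ast/8$, and then $\|w_S-w\|_\ast\ge g^\ast/(8n^5)$. We replace $w'$ by $w_S$ if this increases $W_0$.
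Now all subgradients at $x$ have dual norm at most $(n^6+2)W_0\le4^{K+1}W_0$. So no further overflow can occur, and the next attempt produces the segment.

In all cases $\|x_0-m\|\lesssim r$ and $n^{-9}\le R\le2r$, so $\rho\in[n^{-10},r]$. The whole procedure makes $n^{o(1)}$ scans, and each scan requests every component $O(K)$ times. It is therefore fast.

\section*{Appendix D: Proof of proposition~\ref{prop:convert}}
Let $\eta_a(i)=\min\{1,(2-d(o_a,i)/\sigma_a)^+\}$. This function is $(1/\sigma_a)$-Lipschitz, equals $1$ on $B(o_a,\sigma_a)$, and vanishes outside $B_a$.
We split $R_a$ into the near part $\eta_aR_a$ and the far part $(1-\eta_a)R_a$, where products are componentwise.
An edge inserted for cell $a$ will have length $\ell_a=\sigma_a/h$ and will join $o_a$ to a node outside $B(o_a,\sigma_a)$. By Proposition~\ref{prop:operations}(c) it adds $3/4$ to $\Psi$.

\myparagraph{Near part}
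For each cell solve the following minimum cost flow problem. Its variables are $y_{aj}\ge0$ for $j\in B_a-B(o_a,\sigma_a)$, and $g_{ae}\in\R$ for the edges $e$ inside $B_a$:
\begin{subequations}
\begin{eqnarray}
\val_a\;=\;\max&&\sigma_a\sum\nolimits_jy_{aj}-\Lambda_0\sum\nolimits_e\ell_e|g_{ae}|\qquad\mbox{s.t.}\\
&&y_a\cdot\pi+\sum\nolimits_eg_{ae}\partial_e\pi=-(\eta_aR_a)\cdot\pi\qquad\forall\pi\in\R^{B_a}\mbox{ with }\pi(o_a)=0\qquad
\label{eq:conservation}
\end{eqnarray}
\end{subequations}
By duality, $\val_a$ is the minimum of $-(\eta_aR_a)\cdot\pi$ over potentials $\pi$ with $\pi(o_a)=0$, with $|\partial_e\pi|\le\Lambda_0\ell_e$ on these edges, and with $\pi\ge\sigma_a$ outside $B(o_a,\sigma_a)$. One such potential is $d(o_a,\cdot)$.

Shortest paths from $o_a$ to nodes of $B_a$ stay in $B_a$, so every such potential has $|\sigma_a-\pi|\le(2\Lambda_0+1)\sigma_a$.
Therefore $\psi_a=\eta_a(\sigma_a-\pi)$, extended by zero, changes by at most $(3\Lambda_0+1)\ell_e$ along every edge $e$ of $G$. So $\psi_a$ is a shape, and
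\begin{equation}
\val_a+\sigma_a\,R_a\cdot\eta_a\;\ge\;\min_{\psi_a\in\calK_a}R_a\cdot\psi_a
\label{eq:duality}
\end{equation}

We also need a bound on the size of the solution. Let $Z_a$ be the maximum of $|R_a\cdot y|$ over $\Lambda$-Lipschitz vectors $y$ supported in $B_a$. By~\eqref{eq:total}, $\sum_aZ_a\lesssim\sqrt{|X|}$.
Inequality~\eqref{eq:duality} gives $\val_a\ge-2Z_a$, and~\eqref{eq:conservation} with $\pi=\min\{d(o_a,\cdot),\sigma_a\}$ gives $\sigma_a\sum_jy_{aj}\le Z_a+\sum_e\ell_e|g_{ae}|$. Together they imply
\begin{equation}
\sum\nolimits_e\ell_e|g_{ae}|\le Z_a\qquad\qquad\sigma_a\sum\nolimits_jy_{aj}\le2Z_a
\label{eq:size}
\end{equation}

\myparagraph{The operations}
We charge $\gamma c\sum_a|g_{ae}|$ to each edge $e$. Then we select at most one of the following mutually exclusive options.
\begin{itemize}
\item For each pair $(a,j)$, with probability $\gamma c\,\ell_a\,y_{aj}$ call $\Insert(o_a,j,\ell_a)$.
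\item For each cell $a$ and round $k$, with probability $\gamma c\,\ell_a\,|\xi_a^k|\,|w^k\cdot\eta_a|/J$ make the {\em far trial} for $(a,k)$ described below.
\end{itemize}
By~\eqref{eq:size}, \eqref{eq:total} and $c\le1/\sqrt{|X|}$, both the cost of the charge and the sum of these probabilities are always $\lesssim\gamma$. We choose $\gamma_0$ so that they are at most $1/8$.

\myparagraph{Far part}
Fix $(a,k)$ and drop the index $k$. Let $w'$ be the greedy vector at the point~\eqref{eq:round} with $\xi_a$ replaced by $-\xi_a$, and let $\delta=\xi_a(w-w')$.
The two points differ by $2p\xi_a\psi_a^+$, which vanishes outside $B(o_a,\sigma_a)$. By F3, $\delta_j\le0$ outside this ball. So the numbers $-(1-\eta_a(j))\delta_j$ are non-negative. Since $\delta$ has zero sum, they add up to
$$\delta\cdot\eta_a\;\le\;|\xi_a|\,\big(|w\cdot\eta_a|+|w'\cdot\eta_a|\big)\;=:\;Y$$
The trial calls $\Insert(o_a,j,\ell_a)$ with probability $-(1-\eta_a(j))\delta_j/Y$ for each $j$, and otherwise does nothing. Given the rounds, this trial thus produces the edge $(o_a,j)$ with probability
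$$-\frac{\gamma c\,\ell_a}{J}\,(1-\eta_a(j))\,\delta_j\cdot\frac{|w\cdot\eta_a|}{|w\cdot\eta_a|+|w'\cdot\eta_a|}$$
(If the denominator is zero then $(1-\eta_a)\delta=0$, and we read the last fraction as $1/2$.)
Negating $\xi_a$ preserves the distribution of round $k$ given the earlier rounds. It leaves $\delta$ unchanged and swaps $w$ with $w'$. So in expectation the last fraction can be replaced by $1/2$, and $\E[\delta]=2\,\E[\xi_aw]$.
Summing over the rounds and adding the first option, we find that $\Insert(o_a,j,\ell_a)$ is called on behalf of cell $a$ with overall probability
\begin{equation}
\gamma c\,\ell_a\;\E\big[y_{aj}-(1-\eta_a(j))R_a(j)\big]
\label{eq:probability}
\end{equation}

\myparagraph{Effect on $D$ and $\Psi$}
We have $u^a_{o_a}=0$ and $|\partial_eu^a|=|\partial_eu|$. So~\eqref{eq:conservation} with $\pi=u^a$ gives $y_a\cdot u^a-\sum_e|g_{ae}||\partial_eu|\le-(\eta_aR_a)\cdot u^a$. By~\eqref{eq:probability},
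$$\E[\Delta D]=\gamma c\;\E\sum_a\Big[y_a\cdot u^a-\sum_e|g_{ae}||\partial_eu|-\big((1-\eta_a)R_a\big)\cdot u^a\Big]\;\le\;-\gamma c\;\E\sum_aR_a\cdot u^a$$
Next, $-\sum_j(1-\eta_a(j))R_a(j)=R_a\cdot\eta_a$ because $R_a$ has zero sum, and $16\le3\Lambda_0/(4h)$. Hence
\begin{eqnarray*}
\E[\Delta\Psi]&=&\gamma c\;\E\sum_a\Big[\frac{3\sigma_a}{4h}\Big(\sum_jy_{aj}+R_a\cdot\eta_a\Big)-16\sum_e\ell_e|g_{ae}|\Big]\\
&\ge&\frac{3\gamma c}{4h}\;\E\sum_a\big[\val_a+\sigma_a\,R_a\cdot\eta_a\big]
\end{eqnarray*}
and~\eqref{eq:duality} gives the required bound. The computation consists of flow problems of total size $n^{1+o(1)}$ and at most one additional greedy vector, so it is fast.

\end{document}
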